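\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}

\newtheorem*{problem*}{Problem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Jb}{\overline{\mathcal{J}}{}}
\newcommand{\Jst}{\overline{\mathfrak{J}}}
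\newcommand{\zt}{z^{\mathrm{trop}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sp}{Sp}

\title{Minimal classes on the generic Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $J^d_K$ be the degree $d$ Jacobian of the generic complex curve of genus $g\geq 3$, defined over the function field $K$ of the moduli space. We determine, for all $g$, $d$ and $k$, whether the minimal class $\theta^k/k!$ is the class of a cycle on $J^d_K$ defined over $K$. For zero-cycles and divisors the answer is given by the strong Franchetta theorem and by a theorem of Kouvidakis. In the intermediate dimensions a new obstruction appears at odd primes. For instance, a one-cycle of minimal class exists if and only if $d$ is prime to $2g-2$. We also compute the least multiple of each minimal class that is algebraic over $K$, except for the exponents of certain primes whose square divides $2g-2$, which we bound. The obstructions are obtained by turning a cycle into a polynomial-valued function on the divisors of a stable graph.
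\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{generic curve} $C_K$ of genus $g\geq 3$ is the generic fiber of the universal curve over the moduli stack $\M_g$ of complex curves. It is defined over the function field $K$ of $\M_g$. The components $J^d_K=\Pic^d_{C_K/K}$ of its Picard scheme are torsors under the \emph{generic Jacobian} $J_K=J^0_K$. Over an algebraic closure of $K$ each of them has a theta class $\theta$ and the \emph{minimal classes}
\[
w_j=\frac{\theta^{g-j}}{(g-j)!}\qquad (0\leq j\leq g).
\]
By Poincar\'e's formula, $w_j$ is the class of any translate of the locus $W_j\subset J^j_K$ of effective line bundles of degree $j$. Over $K$ itself, moving $W_j$ into $J^d_K$ requires a rational point of $J^{d-j}_K$, and usually there is none.

By monodromy, every $j$-dimensional cycle $Z$ on the $K$-variety $J^d_K$ has cohomology class $\mu(Z)\,w_j$ for some integer $\mu(Z)$, see \S\ref{S:stack}. These integers form a non-zero subgroup of $\ZZ$, and we write $m(d,j)$ for its positive generator. Thus $m(d,j)$ is the order of the cokernel of the cycle class map from $\mathrm{CH}_j(J^d_K)$ to the monodromy invariant integral classes.

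\begin{problem*}
For which $g$, $d$ and $0\leq j\leq g-1$ is $w_j$ the class of a cycle on $J^d_K$? More generally, what is $m(d,j)$?
\end{problem*}

The two extreme values of $j$ are classical. The strong Franchetta theorem of Mestrano \cite{Mes} (see also \cite{Kou, Sch}) says that the rational points of $\Pic_{C_K/K}$ are the powers of the canonical bundle. It implies that $m(d,0)=1$ if and only if $2g-2$ divides $d$. For divisors, Kouvidakis \cite[Theorem~1]{Kou} proved that
\begin{equation}\label{E:Kou}
m(d,g-1)=\frac{2g-2}{\gcd(2g-2,\,d-g+1)},
\end{equation}
and the Picard groups of the corresponding stacks were determined in \cite{MV} (see also \cite{ERW}). We know of no earlier treatment of the range $0<j<g-1$.

That range includes the curve class $w_1$, which has a special role. Over $\CC$, its algebraicity on a principally polarized abelian variety is equivalent to the algebraicity of the integral Fourier kernel, by Beckmann and de Gaay Fortman \cite{BdGF}, who build on Moonen and Polishchuk \cite{MP}. It fails for very general principally polarized abelian varieties of dimension at least four \cite{EdGFS}, while complex Jacobians are the standard examples where it holds.

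In this article we answer the first question of the Problem completely. We answer the second one up to the exponents of some primes whose square divides $2g-2$.

\subsection{The algebraic minimal classes}

Fix $g\geq 3$, $d\in\ZZ$ and $0\leq j\leq g-1$. We call an odd prime $p$ \emph{exceptional} for $(g,d,j)$ if there is a power $q\in\{1,p,p^2,\dots\}$ such that
\begin{equation}\label{E:exc}
g-1\equiv d\equiv 0 \pmod{pq}\qquad\text{and}\qquad j\equiv q\pmod{pq}.
\end{equation}
In other words, the lowest non-zero digit of $j$ in base $p$ equals $1$, and both $g-1$ and $d$ are divisible by a higher power of $p$ than $j$ is.

\begin{maintheorem}\label{T:A}
The minimal class $w_j$ is the class of a cycle on $J^d_K$ if and only if the following two conditions hold:
\begin{enumerate}
\item $d\equiv j$ modulo $\gcd(2g-2,2j)$;
\item no odd prime is exceptional for $(g,d,j)$.
\end{enumerate}
\end{maintheorem}

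Theorem \ref{T:A} is a consequence of a quantitative statement. Write $v_p$ for the $p$-adic valuation and set
\begin{equation}\label{E:m0}
m_0(d,j)=\frac{\gcd(2g-2,\,2j)}{\gcd(2g-2,\,2j,\,d-j)}\cdot\prod_{p\text{ exceptional}}p,
\qquad
\kappa=\gcd(2g-2,\,d+j-1,\,d-j+1).
\end{equation}

\begin{maintheorem}\label{T:B}
Let $p$ be a prime.
\begin{enumerate}
\item\label{T:B1} If $p^2\nmid\kappa$, then $v_p(m(d,j))=v_p(m_0(d,j))$.
\item\label{T:B2} If $p^2\mid\kappa$, then $1=v_p(m_0(d,j))\leq v_p(m(d,j))\leq v_p(\kappa)$.
\end{enumerate}
In particular, $m(d,j)$ and $m_0(d,j)$ always have the same prime factors, and they are equal whenever $\kappa$ is squarefree.
\end{maintheorem}

For $j=0$ and $j=g-1$ no prime is exceptional and $\kappa$ divides $2$. So Theorem \ref{T:B} gives the index $m(d,0)=(2g-2)/\gcd(2g-2,d)$ and recovers \eqref{E:Kou}; the proof uses neither \cite{Mes} nor \cite{Kou}. The first factor of $m_0(d,j)$ interpolates between these two formulas, whereas the exceptional primes occur only in the intermediate dimensions. We do not determine the exact exponent in part \eqref{T:B2}, see Remark \ref{R:corner}.

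\subsection{The tropical perspective}

The upper bounds in Theorem \ref{T:B} come from tautological bundles on symmetric powers of $C_K$. For the lower bounds we take the closure of a cycle in the compactified universal Jacobian $\Jb^d$ \emph{without stability condition}, as studied by Melo, Molcho, Ulirsch and Viviani \cite{MMUV}. This stack is smooth, so the closure has a cohomology class. It also contains decomposable sheaves, whose automorphism groups are tori.

Let $X$ be a stable curve of genus $g$ with smooth rational components, and let $G$ be its dual graph. The sheaves on $X$ that split along all components are indexed by the divisors of degree $d+1-g$ on $G$. Restricting a class $z\in H^{2k}(\Jb^d,\ZZ)$ to the classifying spaces of their tori gives a function $\zt$ on these divisors. Its values are integral polynomials of degree $k$ in linear forms $x_e$ attached to the oriented edges of $G$. Let $\Delta_e$ be the difference operator for moving one chip along $e$. The following is proved in Theorem \ref{T:trop}.

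\begin{maintheorem}\label{T:C}
Suppose that $z$ restricts to $\mu\cdot\theta^k/k!$ on the Jacobians of smooth curves.
\begin{enumerate}
\item The function $\zt$ is equivariant for $\Aut(X)$.
\item For every set $S$ of edges, the values of $\big(\prod_{e\in S}\Delta_e\big)\zt$ are divisible by $\prod_{e\in S}x_e$.
\item If $|S|=k$ and $G\setminus S$ is connected, then the quotient is the constant $\mu$.
\end{enumerate}
\end{maintheorem}

We apply this to two graphs with cyclic symmetry. The M\"obius ladder gives the first factor of $m_0(d,j)$. The cycle with doubled edges gives the exceptional primes; when $q>1$ the argument rests on the theorem of von Staudt and Clausen. The divisibility conditions are of the type introduced by Goresky, Kottwitz and MacPherson \cite{GKM}. Stable curves with symmetric dual graphs were used to obstruct Galois sections of the generic curve by Li, Litt, Salter and Srinivasan \cite{LLSS}.

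\subsection{One-cycles and the Fourier transform}

In the last section we specialize to $j=1$. Let $\cP$ be the Poincar\'e bundle on $J_K\times_K J_K$.

\begin{maintheorem}\label{T:D}
\noindent
\begin{enumerate}
\item\label{T:D1} The integer $m(d,1)$ divides $\gcd(d,2g-2)$ and has the same prime factors. In particular, $J^d_K$ has a one-cycle of minimal class if and only if $d$ is prime to $2g-2$.
\item\label{T:D2} Let $p$ be an odd prime. The Fourier kernel $\exp(c_1(\cP))$ is the cohomology class of a cycle on $J_K\times_KJ_K$ with coefficients in $\ZZ_{(p)}$ if and only if $p\nmid g-1$.
\item\label{T:D3} Suppose that multiplication by an integer $u$ on $J_K$ factors through a product of Jacobians of curves over $K$, each having a rational divisor class of degree one. Then every odd prime factor of $g-1$ divides $u$.
\end{enumerate}
\end{maintheorem}

The closest earlier result to part \eqref{T:D3} is due to Petrov and Skorobogatov \cite[Theorems~1 and~3]{PS}. They found a Jacobian surface over $\QQ$ that is not a direct factor of such a product, by means of an obstruction at the prime $2$. By Theorem \ref{T:D}, obstructions exist for Jacobians at every odd prime.

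\subsection*{Notation}
We work over $\CC$, and cohomology is singular cohomology with integer coefficients. Throughout,
\[
k=g-j\geq 1,\qquad N=g-1,\qquad \chi=d+1-g.
\]

\section{The compactified universal Jacobian}

In this section we extend cycles on $J^d_K$ to a stack of sheaves on stable curves, and we compute $\mu(Z)$ as a degree on a product of projective lines in the boundary.

\subsection{The stack and the multiplicity of a class}\label{S:stack}

\begin{definition}
For $2h-2+n>0$, let $\Jst_{h,n,d}$ be the stack of pairs $(X,F)$, where $X$ is a stable $n$-pointed curve of genus $h$ and $F$ is a torsion-free sheaf on $X$, of rank one on every component, with $\chi(F)=d+1-h$. The sheaf $F$ is not required to be simple or semistable.
\end{definition}

We need the following facts. They are proved in \cite[\S 3]{MMUV} (see in particular Remark~3.2 and Proposition~3.3 there) in the language of line bundles on quasi-stable curves, which is equivalent to ours by \cite{EP}.

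\begin{proposition}\label{P:stack}
The stack $\Jst_{h,n,d}$ is a smooth and connected algebraic stack. The pairs with $X$ smooth form a dense open substack.
\end{proposition}

Let $\Jb^d$ be the rigidification of $\Jst_{g,0,d}$ by the scalar automorphisms $\Gm$. It is smooth as well. Its open substack $\J^d$ over $\M_g$ is the relative Picard scheme in degree $d$ of the universal curve. Since $g\geq 3$, the stack $\M_g$ is generically a scheme, and the generic fiber of $\J^d\to\M_g$ is $J^d_K$.

For a smooth curve $C$, the monodromy group acts on $H^{2k}(\Pic^d(C))=\bigwedge^{2k}H^1(C)$ through the full group $\Sp_{2g}(\ZZ)$. This group is Zariski dense in $\Sp_{2g}$, so its rational invariants are spanned by $\theta^k$. As $w_j=\theta^k/k!$ is integral and indivisible, the integral invariants are $\ZZ\,w_j$.

\begin{definition}
The \textbf{multiplicity} of a class $z\in H^{2k}(\Jb^d)$ is the integer $\mu(z)$ such that $z$ restricts to $\mu(z)\,w_j$ on $\Pic^d(C)$ for every smooth curve $C$. The multiplicity $\mu(Z)$ of a $j$-cycle $Z$ on $J^d_K$ is defined in the same way, after spreading $Z$ out over a dense open subset of $\M_g$.
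\end{definition}

\begin{lemma}\label{L:extend}
For every $j$-cycle $Z$ on $J^d_K$ there is a class $z\in H^{2k}(\Jb^d)$ with $\mu(z)=\mu(Z)$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is integral. Its closure $\overline Z$ has pure codimension $k$ in the smooth stack $\Jb^d$. The sheaves of cohomology with support in $\overline Z$ vanish in degrees less than $2k$. Hence the fundamental classes of $\overline Z$ on smooth charts glue to a class in $H^{2k}_{\overline Z}(\Jb^d)$, and we take for $z$ its image in $H^{2k}(\Jb^d)$.
\end{proof}

\subsection{Cubes of sheaves}

The next construction goes back to Oda and Seshadri \cite{OS}; see also \cite{Bho}. Let $X$ be a stable curve of genus $g$, let $S$ be a set of nodes, and let $\nu\colon X_S\to X$ be the normalization at $S$. Write $a_e,b_e\in X_S$ for the points over $e\in S$. Let $L$ be a torsion-free sheaf of rank one on $X_S$ with $\chi(L)=\chi+|S|$. It is invertible at the smooth points $a_e$ and $b_e$, and the fiber of $\nu_*L$ at $e$ is $L_{a_e}\oplus L_{b_e}$.

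\begin{definition}\label{D:cube}
The \textbf{cube} of $(X,S,L)$ is
\[
P_S(L)=\prod_{e\in S}\PP(L_{a_e}\oplus L_{b_e})\cong(\PP^1)^S,
\]
where $\PP$ parametrizes one-dimensional quotients. On $X\times P_S(L)$ we set
\[
\cF=\ker\Big(\nu_*L\boxtimes\cO\longrightarrow\bigoplus_{e\in S}\CC_e\boxtimes Q_e\Big),
\]
where $\CC_e$ is the skyscraper sheaf at $e$ and $Q_e$ is the universal quotient on the factor indexed by $e$.
\end{definition}

The displayed map is a surjection between sheaves that are flat over $P_S(L)$. So $\cF$ is flat, and its fibers are subsheaves of $\nu_*L$ of colength $|S|$. It therefore defines a morphism $f\colon P_S(L)\to\Jb^d$.

\begin{proposition}\label{P:degree}
Let $z\in H^{2k}(\Jb^d)$. If $|S|=k$ and $X_S$ is connected, then
\[
\int_{P_S(L)}f^*z=\mu(z).
\]
\end{proposition}

\begin{proof}
We first show that the integral does not depend on $(X,S,L)$. The curve $X_S$, marked by the points $a_e,b_e$, is a stable $2k$-pointed curve of genus $j$, and $\chi(L)=d+1-j$. So $(X_S,L)$ is a point of $\Jst_{j,2k,d}$. Gluing the marked points in pairs and applying Definition \ref{D:cube} in families gives a $(\PP^1)^k$-bundle over $\Jst_{j,2k,d}$ with a morphism to $\Jb^d$. The degree of $z$ on the fibers is locally constant, hence constant by Proposition \ref{P:stack}. Call it $\mu'$.

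Next we compute $\mu'$ on curves with elliptic tails. Fix a smooth curve $B$ of genus $j$ with distinct points $y_1,\dots,y_k$, and a line bundle $M$ of degree $d$ on $B$. Given stable pointed curves $(E_i,o_i)$ of genus one for $1\leq i\leq k$, let $Y$ be obtained by attaching $E_i$ to $B$ via $o_i=y_i$. This curve is stable because $2j-2+k=g-2+j>0$. Let $\overline J(E_i)$ be the fine moduli space of torsion-free sheaves of rank one on $E_i$ with Euler characteristic zero and a trivialization at $o_i$. It is isomorphic to $E_i$, also in families \cite[\S 8]{AK}. Gluing the universal sheaves to $M$, using fixed trivializations of the fibers $M_{y_i}$, gives a morphism
\[
h\colon\overline J(E_1)\times\dots\times\overline J(E_k)\longrightarrow\Jb^d.
\]
The sources form a flat proper family over the connected stack $(\Mb_{1,1})^k$, and $h$ is defined on the total space. Hence $\int h^*z$ is independent of the $E_i$.

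Suppose that every $E_i$ is nodal. Let $S$ consist of their $k$ nodes, and let $L$ be the line bundle on $Y_S$ that equals $M$ on $B$ and is trivial on the $k$ rational tails. The $i$-th factor of $P_S(L)$ parametrizes the subsheaves of colength one of the direct image of $\cO_{\PP^1}$ on $E_i$. Every line bundle of degree zero on $E_i$ occurs exactly once among them. So $f$ is the composition of $h$ with a birational morphism $P_S(L)\to\prod\overline J(E_i)$, and $\int h^*z=\mu'$.

Suppose instead that every $E_i$ is smooth. Then $Y$ has compact type, and $h$ is the restriction to $\{M\}\times\prod\Pic^0(E_i)$ of the natural morphism
\[
\Pic^d(B)\times\prod_i\Pic^0(E_i)\longrightarrow\Jb^d.
\]
Along a smoothing of $Y$, this product is the special fiber of a smooth proper family that maps to $\Jb^d$ and whose other fibers are degree $d$ Jacobians of smooth curves. The class $\theta$ specializes to the product polarization $\theta_B+\theta_1+\dots+\theta_k$. Hence $h^*z=\mu(z)\,(\theta_1+\dots+\theta_k)^k/k!$, which has degree $\mu(z)$. We conclude that $\mu'=\mu(z)$.
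\end{proof}

\section{Tropicalization of cohomology classes}

We now attach to a class on $\Jb^d$ a function on the divisors of a graph, and prove Theorem \ref{T:C}.

Let $X$ be a stable curve of genus $g$ whose components $X_v$ are all isomorphic to $\PP^1$, and let $G$ be its dual graph, with vertex set $V$. Let $\Div_\chi(G)$ be the set of divisors $D=\sum_{v\in V}D(v)\,v$ of degree $\chi$. For such a divisor, the sheaf
\[
F_D=\bigoplus_{v\in V}\cO_{X_v}\big(D(v)-1\big)
\]
on $X$ has Euler characteristic $\chi$. The torus $\widetilde T=\Gm^V$ acts on it by scaling the summands. Setting $T=\widetilde T/\Gm$ and rigidifying, we obtain a morphism $\iota_D\colon BT\to\Jb^d$.

Let $t_v\in H^2(B\widetilde T)$ be the first Chern class of the inverse of the character by which $\widetilde T$ acts on the summand indexed by $v$. Then
\[
A:=H^*(BT)=\ZZ[\,t_v-t_u : u,v\in V\,]\subset\ZZ[\,t_v: v\in V\,]=H^*(B\widetilde T).
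\]
We write $A_i$ for the polynomials of degree $i$ in $A$, with $A_i=0$ for $i<0$.

\begin{definition}
The \textbf{tropicalization} of $z\in H^{2k}(\Jb^d)$ at $X$ is the function
\[
\zt\colon\Div_\chi(G)\longrightarrow A_k,\qquad D\longmapsto\iota_D^*z.
\]
\end{definition}

Orient the edges of $G$. For an edge $e$ from $u_e$ to $v_e$ and a function $\phi$ on $\Div_\chi(G)$, put
\[
x_e=t_{v_e}-t_{u_e},\qquad(\Delta_e\phi)(D)=\phi(D+v_e-u_e)-\phi(D).
\]
The graph has no loops, so $x_e\neq 0$. For a set $S$ of edges, put $x_S=\prod_{e\in S}x_e$ and $\Delta_S=\prod_{e\in S}\Delta_e$.

\begin{theorem}\label{T:trop}
Let $z\in H^{2k}(\Jb^d)$ and $D\in\Div_\chi(G)$.
\begin{enumerate}[label={\textup{(\roman*)}}]
\item\label{T:trop1} For $\sigma\in\Aut(X)$ we have $\zt(\sigma D)=\sigma\,\zt(D)$, where $\sigma t_v=t_{\sigma v}$.
\item\label{T:trop2} For every set $S$ of edges we have $\Delta_S\zt(D)\in x_S\,A_{k-|S|}$.
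\item\label{T:trop3} If $|S|=k$ and $G\setminus S$ is connected, then $\Delta_S\zt(D)=\mu(z)\,x_S$.
\end{enumerate}
\end{theorem}

\begin{proof}
For part \ref{T:trop1}, note that $\sigma$ lifts to an isomorphism of pairs $(X,F_D)\cong(X,F_{\sigma D})$, which intertwines the actions of $\widetilde T$ through the permutation of the factors induced by $\sigma$.

We prove parts \ref{T:trop2} and \ref{T:trop3} together. Put $D'=D+\sum_{e\in S}v_e$ and consider the sheaf $L=\bigoplus_v\cO_{X_v}(D'(v)-1)$ on $X_S$. The torus $\widetilde T$ acts on $L$, hence on the cube $P=P_S(L)$, and the family $\cF$ is equivariant. The diagonal $\Gm$ acts trivially on $P$ and by scalars on $\cF$. So $f$ descends to a morphism $[P/T]\to\Jb^d$, and $z$ pulls back to a class $z_T\in H^{2k}_T(P)$ lifting $f^*z$.

The fixed points of $P$ correspond to the subsets $S'\subseteq S$. At such a point, the chosen quotient is the fiber of $L$ on $X_{u_e}$ for $e\in S'$, and the fiber of $L$ on $X_{v_e}$ for $e\in S\setminus S'$. The corresponding sheaf is $F_{D_{S'}}$ with its scaling action, where
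\[
D_{S'}=D+\sum_{e\in S'}(v_e-u_e).
\]
The tangent line to a factor of $P$ consists of the homomorphisms from the kernel to the quotient. Its weight is $x_e$ for $e\in S'$ and $-x_e$ for $e\in S\setminus S'$. By the localization formula \cite{AB}, the equivariant integral of $z_T$ is
\[
\int_Pz_T=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\,\frac{\zt(D_{S'})}{x_S}=\frac{\Delta_S\zt(D)}{x_S}.
\]
The left side lies in $A_{k-|S|}$, which gives \ref{T:trop2}. When $|S|=k$ it is the ordinary degree of $f^*z$, so \ref{T:trop3} follows from Proposition \ref{P:degree}.
\end{proof}

\begin{remark}
For $d=g-1$ the inverse of the determinant of cohomology descends to $\Jb^{g-1}$. Its first Chern class $z$ has multiplicity one, and $\zt(D)=\sum_vD(v)\,t_v$. Here $\Delta_e\zt=x_e$ for every edge.
\end{remark}

\section{Obstructions from symmetric graphs}

This section establishes the lower bounds. They hold for all cohomology classes on $\Jb^d$, whether algebraic or not.

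\begin{theorem}\label{T:lower}
For every $z\in H^{2k}(\Jb^d)$, the multiplicity $\mu(z)$ is divisible by $m_0(d,j)$. In particular, $m_0(d,j)$ divides $m(d,j)$.
\end{theorem}

If $p$ is exceptional, then $v_p(d-j)=v_p(2j)$ by \eqref{E:exc}, so $p$ does not divide the first factor in \eqref{E:m0}. Theorem \ref{T:lower} therefore follows from Propositions \ref{P:ladder} and \ref{P:cycle} below, together with Lemma \ref{L:extend}. We fix $z$ and write $\mu=\mu(z)$.

\subsection{The M\"obius ladder}

\begin{proposition}\label{P:ladder}
The integer $\mu\cdot(d-j)$ is divisible by $\gcd(2g-2,2j)$.
\end{proposition}

\begin{proof}
Let $G$ be the graph with vertex set $\ZZ/2N$, with the $2N$ \emph{rim edges} $\{i,i+1\}$ and the $N$ \emph{rungs} $\{i,i+N\}$. It is trivalent of genus $N+1=g$. Let $X$ be the stable curve with rational components and dual graph $G$. Each component has three special points, so every automorphism of $G$ comes from an automorphism of $X$.

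Let $\Gamma$ be the group of rotations of order $\gcd(2N,2j)$. It acts freely on the vertices. It contains the half-turn, so its orbits on the set of rungs have $\gcd(N,j)$ elements. This number divides $N-j=k-1$, and $0\leq k-1\leq N$. Hence there is a $\Gamma$-invariant set $S$ of $k-1$ rungs.

For a divisor $D'$ of degree $\chi+k-1=d-j$, define
\[
\ell(D')=\frac{1}{x_S}\,\Delta_S\zt\Big(D'-\sum_{e\in S}v_e\Big)
=\sum_{(y_e)}\frac{\zt\big(D'-\sum_{e\in S}y_e\big)}{\prod_{e\in S}(t_{\bar y_e}-t_{y_e})}.
\]
The last sum runs over all choices of an endpoint $y_e$ of each $e\in S$, and $\bar y_e$ denotes the other endpoint. By Theorem \ref{T:trop}\ref{T:trop2}, $\ell(D')$ lies in $A_1$; that is, it is an integral linear form in the $t_v$ whose coefficients add up to zero. The second expression does not involve the orientations, so $\ell$ is $\Gamma$-equivariant by Theorem \ref{T:trop}\ref{T:trop1}.

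If $e$ is a rim edge from $u$ to $v$, then $S\cup\{e\}$ has $k$ elements and its complement is connected. Theorem \ref{T:trop}\ref{T:trop3} gives
\[
\ell(D'+v-u)-\ell(D')=\mu\,(t_v-t_u).
\]
Any two divisors of the same degree are related by moving chips along the rim. So the linear form
\[
\sum_va_vt_v:=\ell(D')-\mu\sum_vD'(v)\,t_v
\]
does not depend on $D'$, and it is therefore $\Gamma$-invariant. Since $\Gamma$ acts freely on the vertices, $|\Gamma|$ divides $\sum_va_v=-\mu\,(d-j)$.
\end{proof}

\subsection{The doubled cycle}

\begin{proposition}\label{P:cycle}
Every exceptional prime divides $\mu$.
\end{proposition}

The proof needs the following numerical statement.

\begin{lemma}\label{L:staudt}
Let $p$ be an odd prime, let $q>1$ be a power of $p$, and let $\Gamma$ be a cyclic group of order $pq$. Let $\psi$ be a translation invariant function from the set of subsets of $\Gamma$ to $\ZZ$. Assume that for every $B\subseteq\Gamma$:
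\begin{enumerate}[label={\textup{(\alph*)}}]
\item\label{L:a} $\psi(B)=0$ if $|B|<q-1$, and $\psi(B)=\mu$ if $|B|=q-1$;
\item\label{L:b} $\psi(B)$ is divisible by the order of the stabilizer of $B$;
\item\label{L:c} $\sum_{B'\subsetneq B}\psi(B')$ is divisible by $q$.
\end{enumerate}
Then $p$ divides $\mu$.
\end{lemma}

\begin{proof}
Write $\sum_{B'\subsetneq B}\psi(B')=q\,\eta(B)$. For $0\leq i\leq pq$, let $\psi_i$ and $\eta_i$ be the averages of $\psi$ and $\eta$ over the subsets with $i$ elements. Then
\begin{equation}\label{E:avg}
\sum_{l<i}\binom il\psi_l=q\,\eta_i,\qquad\eta_i=0\ \text{ for }i<q,\qquad\eta_q=\mu.
\end{equation}
For $1\leq i\leq pq$ we have $v_p\binom{pq}{i}=v_p(pq)-v_p(i)$. The stabilizer of a subset with $i$ elements has order dividing $i$, so the size of its orbit has valuation at least $v_p(pq)-v_p(i)$. Since $\eta$ is integral and invariant, we get $\eta_i\in\ZZ_{(p)}$. By \ref{L:b}, the sum of $\psi$ over any orbit is divisible by $pq$, so $v_p(\psi_i)\geq v_p(i)$. In particular,
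\begin{equation}\label{E:psih}
\psi_h\in q\,\ZZ_{(p)}\qquad\text{for }h=(p-1)q.
\end{equation}

Let $\beta_l$ be the Bernoulli numbers. The difference equation of the Bernoulli polynomial of degree $h+1$ reads
\[
(h+1)\,y^h=\sum_{i=0}^{h+1}\binom{h+1}{i}\beta_{h+1-i}\big((y+1)^i-y^i\big).
\]
Note that $h+1\leq pq$. Applying the linear map $y^l\mapsto\psi_l$ and using \eqref{E:avg} and \eqref{E:psih}, we obtain
\[
\sum_{i=q}^{h+1}\binom{h+1}{i}\beta_{h+1-i}\,\eta_i=\frac{(h+1)\,\psi_h}{q}\in\ZZ_{(p)}.
\]
By the theorem of von Staudt and Clausen, $p\beta_l$ lies in $\ZZ_{(p)}$. It is congruent to $-1$ modulo $p$ if $l$ is a positive multiple of $p-1$, and to $0$ otherwise. Multiplying the last sum by $p$ therefore gives
\[
\sum_{\substack{q\leq i\leq h\\ i\equiv 1\ (\mathrm{mod}\ p-1)}}\binom{(p-1)q+1}{i}\,\eta_i\equiv 0\pmod p.
\]
By Lucas' theorem, the binomial coefficient vanishes modulo $p$ unless $i=lq$ or $i=lq+1$ with $0\leq l\leq p-1$. We have $q\equiv 1$ modulo $p-1$. So $i=lq+1$ is congruent to $1$ only for $l=0$ and $l=p-1$, and both values are outside the range of summation. Likewise $i=lq$ is congruent to $1$ only for $l=1$. What remains is $(p-1)\,\eta_q\equiv 0$, and $p$ divides $\mu$.
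\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cycle}]
Let $p$ and $q$ be as in \eqref{E:exc}. In particular $N\geq 3$.

\textbf{The graph.} Take copies of $\PP^1$ indexed by $i\in\ZZ/N$, and glue the points $0,1$ of the $i$-th copy to the points $2,\infty$ of the next one. This gives a stable curve $X$ of genus $g$ on which $\ZZ/N$ acts by rotation. Its dual graph has two edges $e_i,e_i'$ from the vertex $i$ to the vertex $i+1$. They define the same linear form $x_i=t_{i+1}-t_i$ and the same operator $\Delta_i$, and
\[
A=\ZZ[\,x_i:i\in\ZZ/N\,]\big/\big(\textstyle\sum_ix_i\big).
\]
For $S\subseteq\ZZ/N$ we now write $x_S=\prod_{i\in S}x_i$ and $\Delta_S=\prod_{i\in S}\Delta_i$. Theorem \ref{T:trop}, applied to the set of edges $\{e_i\}_{i\in S}\cup\{e_i'\}_{i\in S'}$, shows for all $S,S'\subseteq\ZZ/N$ that
\begin{equation}\label{E:double}
\Delta_S\Delta_{S'}\zt(D)\in x_Sx_{S'}A,\qquad\text{and}\qquad\Delta_S\zt(D)=\mu\,x_S\ \text{ if }|S|=k.
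\end{equation}
Moving a chip once around the cycle does not change a divisor. Hence $\prod_i(1+\Delta_i)=1$, that is,
\begin{equation}\label{E:turn}
\sum_{\emptyset\neq S'\subseteq\ZZ/N}\Delta_{S'}=0.
\end{equation}

\textbf{Reduction to one orbit.} Let $\Gamma\subseteq\ZZ/N$ be the subgroup of order $pq$. Since $pq$ divides $\chi=d-N$, there is a $\Gamma$-invariant divisor $D_0$ of degree $\chi$. From $0\leq j\leq N$ and \eqref{E:exc} we get $q\leq j\leq N-pq+q$. So $N-j-pq+q$ is a multiple of $pq$ between $0$ and $N-pq$, and we can choose a $\Gamma$-invariant subset $S_0$ of $(\ZZ/N)\setminus\Gamma$ of this cardinality. Then
\[
k=|S_0|+k',\qquad\text{where }k'=pq-q+1.
\]
Let $R=\ZZ[\,x_i:i\in\Gamma\,]$ and $s=\sum_{i\in\Gamma}x_i$. Setting $x_i=0$ for $i\notin\Gamma$ defines a $\Gamma$-equivariant homomorphism $A\to R/(s)$. For $S,S'\subseteq\Gamma$, let $c_{S,S'}\in R/(s)$ be the image of
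\[
\frac{\Delta_{S_0\cup S}\,\Delta_{S'}\,\zt(D_0)}{x_{S_0\cup S}\,x_{S'}}\in A,
\]
and put $c_S=c_{S,\emptyset}$. These elements have the following properties:
\begin{itemize}
\item $c_S$ is homogeneous of degree $k'-|S|$, and $c_S=\mu$ if $|S|=k'$;
\item $c_{\sigma S}=\sigma c_S$ for $\sigma\in\Gamma$;
\item $c_{S,S'}=c_{S\cup S'}$ if $S$ and $S'$ are disjoint.
\end{itemize}
Apply \eqref{E:turn} to the function $\Delta_{S_0\cup S}\zt$, evaluate at $D_0$, and divide by $x_{S_0\cup S}$ in the domain $A$. By \eqref{E:double} the term indexed by $S'$ is still divisible by $x_{S'}$, so it maps to zero in $R/(s)$ unless $S'\subseteq\Gamma$. We obtain
\begin{equation}\label{E:rel}
\sum_{\emptyset\neq S'\subseteq\Gamma}x_{S'}\,c_{S,S'}=0\quad\text{in }R/(s),\qquad\text{for every }S\subseteq\Gamma.
\end{equation}

\textbf{The case $q=1$.} Here $|\Gamma|=k'=p$. Take $S=\emptyset$ in \eqref{E:rel}, and apply the $\Gamma$-invariant ring homomorphism $R/(s)\to\ZZ/p$ that sends every $x_i$ to $1$. The non-empty proper subsets of $\Gamma$ fall into orbits of size $p$, so their contributions cancel. The subset $S'=\Gamma$ contributes $\mu$. Hence $p$ divides $\mu$.

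\textbf{The case $q>1$.} Each graded piece of $R$ is a permutation module for $\Gamma$, so $H^1(\Gamma',R)=0$ for every subgroup $\Gamma'$. By the exact sequence $0\to R\xrightarrow{s}R\to R/(s)\to 0$, every homogeneous $\Gamma'$-invariant element of $R/(s)$ has a homogeneous $\Gamma'$-invariant lift. We apply this to one set $S$ in each orbit and to its stabilizer, and then translate. This gives lifts $\tilde c_S\in R$ of the $c_S$ with $\tilde c_{\sigma S}=\sigma\tilde c_S$.

For $B\subseteq\Gamma$ and $F\in R$, write $[x_B]F$ for the coefficient of the monomial $x_B$ in $F$, and put
\[
\Lambda_B(F)=\sum_{I\subseteq B,\ |I|=q-1}[x_{B\setminus I}]F.
\]
A set with $q$ elements has $q$ subsets with $q-1$ elements. From this and from the definition we get
\begin{equation}\label{E:Lambda}
\Lambda_B(sF)=q\sum_{I\subseteq B,\ |I|=q}[x_{B\setminus I}]F,
\qquad
\Lambda_B(x_{S'}F)=\begin{cases}\Lambda_{B\setminus S'}(F)&\text{if }S'\subseteq B,\\ 0&\text{otherwise.}\end{cases}
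\end{equation}
Define $\psi(B)=\Lambda_B(\tilde c_{\Gamma\setminus B})$. This function is translation invariant, and we check the hypotheses of Lemma \ref{L:staudt}.

If $|B|<q-1$ the sum defining $\Lambda_B$ is empty. If $|B|=q-1$, then $|\Gamma\setminus B|=k'$ and $\psi(B)=\mu$. This is \ref{L:a}.

The stabilizer of $B$ fixes $\tilde c_{\Gamma\setminus B}$. It acts freely on the subsets $I\subseteq B$ with $q-1$ elements, because a subset of $\Gamma$ with non-trivial stabilizer has cardinality divisible by $p$. This gives \ref{L:b}.

Finally, take $S=\Gamma\setminus B$ in \eqref{E:rel} and lift the relation to $R$, using $\tilde c_{S\cup S'}$ as the lift of $c_{S,S'}$ when $S'\subseteq B$. The lifted sum is a multiple of $s$. Applying $\Lambda_B$ and using \eqref{E:Lambda}, we find that $\sum_{\emptyset\neq S'\subseteq B}\psi(B\setminus S')$ is divisible by $q$. This is \ref{L:c}, and Lemma \ref{L:staudt} shows that $p$ divides $\mu$.
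\end{proof}

\section{Construction of cycles}

In this section we construct enough cycles over $K$ to prove Theorems \ref{T:A} and \ref{T:B}. Their classes are computed on a general complex fiber.

\subsection{Tautological cycles}

\begin{proposition}\label{P:taut}
Let $n>j$ be an integer and let $\ell$ be a multiple of $2g-2$. Then $J^n_K$ has $j$-cycles of multiplicities
\[
\binom{\ell-2j}{n-j}\qquad\text{and}\qquad(2g-2-\ell)-(k-1)(n-j+1).
\]
\end{proposition}

The first number comes from the classical formula for divisors subordinate to a linear series \cite[Chapter~VIII, \S 3]{ACGH}. For $j=1$ the corresponding curves in the Jacobian were studied by Colombo and van Geemen \cite{CvG}.

\begin{proof}
Let $\alpha\colon\Sym^nC_K\to J^n_K$ be the Abel map. The power of the canonical bundle of degree $\ell$ defines a tautological bundle $E$ of rank $n$ on $\Sym^nC_K$, whose fiber at a divisor is the space of sections of the line bundle restricted to that divisor. Both $\alpha$ and $E$ are defined over $K$.

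On a complex fiber, let $x$ be the class of the locus of divisors containing a given point, and put $r=n-\ell+g-1$. By \cite[Chapter~VIII, Lemma~2.5]{ACGH},
\[
\ch(E)=(\ell-g+1)+(r+\theta)e^{-x},\qquad\text{and hence}\qquad c(E)=(1-x)^r\exp\Big(\frac{\theta}{1-x}\Big).
\]
Put $\delta=n-j$. Poincar\'e's formula gives $\alpha_*x^i=w_{n-i}$ for $0\leq i\leq n$, where $w_l=0$ for $l>g$. Therefore
\[
\alpha_*\Big(x^{\delta-i}\,\frac{\theta^i}{i!}\Big)=\binom ki\,w_j\qquad(0\leq i\leq\delta).
\]
So the multiplicity of $\alpha_*c_\delta(E)$ is the coefficient of $y^\delta$ in
\[
\sum_i\binom ki\,y^i(1-y)^{r-i}=(1-y)^{r-k}.
\]
This coefficient is $\binom{\delta-r+k-1}{\delta}=\binom{\ell-2j}{n-j}$.

The class $(-1)^\delta\,\delta!\,\ch_\delta(E)=r\,x^\delta-\delta\,\theta\,x^{\delta-1}$ is a polynomial with integer coefficients in the Chern classes of $E$, so it is also the class of a cycle over $K$. The image of this cycle under $\alpha$ has multiplicity $r-\delta k$. Since $n=\delta+g-k$, this equals $(2g-2-\ell)-(k-1)(\delta+1)$.
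\end{proof}

\subsection{Changing the degree}

\begin{lemma}\label{L:ops}
\noindent
\begin{enumerate}[label={\textup{(\roman*)}}]
\item\label{L:ops1} $m(j,j)=1$, and $m(d,j)=m(-d,j)=m(d+2g-2,j)$.
\item\label{L:ops2} $m(d,j)$ divides $2g-2$ and $(k-1)\kappa$.
\item\label{L:ops3} For a prime $p$, the number $v_p(m(d,j))$ depends on $d$ only through $v_p(\gcd(d,2g-2))$.
\item\label{L:ops4} If $d=d_1+d_2$ and $j=j_1+j_2$ with $j_1,j_2\geq 0$, then $m(d,j)$ divides $\binom{j}{j_1}\,m(d_1,j_1)\,m(d_2,j_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part \ref{L:ops1} follows by using the cycle $W_j$, dualization, and tensor product with the canonical bundle.

For part \ref{L:ops2}, choose $n>j$ congruent to $d$ modulo $2g-2$, and use the second cycle of Proposition \ref{P:taut} with $\ell=0$ and with $\ell=2g-2$. We see that $2g-2$ and $(k-1)(d-j+1)$ are multiplicities of cycles on $J^d_K$. (In particular the group of multiplicities is non-zero.) Replacing $d$ by $-d$, the same holds for $(k-1)(d+j-1)$, and hence for $(k-1)\kappa$.

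For part \ref{L:ops3}, let $u$ be an integer prime to $p$, and consider the finite flat morphism $J^d_K\to J^{ud}_K$ given by $L\mapsto L^{\otimes u}$. Push-forward multiplies multiplicities by $u^{2j}$ and pull-back multiplies them by $u^{2k}$. Hence $v_p(m(ud,j))=v_p(m(d,j))$. If $\gcd(d,2g-2)$ and $\gcd(d',2g-2)$ have the same $p$-adic valuation, then there are $u,u'$ prime to $p$ with $ud\equiv u'd'$ modulo $2g-2$, and we conclude by \ref{L:ops1}.

For part \ref{L:ops4}, push forward a product of cycles along the tensor product map $J^{d_1}_K\times_KJ^{d_2}_K\to J^d_K$. The Pontryagin product of $w_{j_1}$ and $w_{j_2}$ is $\binom{j}{j_1}w_j$, since this binomial coefficient is the degree of the addition map $\Sym^{j_1}C\times\Sym^{j_2}C\to\Sym^jC$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{T:B}]
Fix a prime $p$, write $v=v_p$, $m=m(d,j)$ and $m_0=m_0(d,j)$, and set
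\[
a=v(2g-2),\qquad b=\min(v(d),a),\qquad c=\min(v(j),a),\qquad c'=\min(v(2j),a).
\]
The first factor of $m_0$ has valuation $c'-\min(c',v(d-j))$. An odd prime $p$ is exceptional if and only if $b>c$ and $j/p^c\equiv 1$ modulo $p$. By Theorem \ref{T:lower} we have $v(m_0)\leq v(m)$. We bound $v(m)$ from above in five cases.

\emph{Case 1: $b=c$.} By Lemma \ref{L:ops}\ref{L:ops1} and \ref{L:ops3}, $v(m)=v(m(j,j))=0$.

\emph{Case 2: $b<c$.} Here $v(d-j)=b$, so $v(m_0)=c'-b$. Put $n=j+p^b$, so that $v(n)=b$. Choose a multiple $\ell>2j$ of $2g-2$ with $v(\ell-2j)=c'$; of any two consecutive multiples, at least one has this property. Since $c'>b$, all factors of the product in
\[
\binom{\ell-2j}{p^b}=\frac{\ell-2j}{p^b}\prod_{i=1}^{p^b-1}\frac{\ell-2j-i}{i}
\]
are $p$-adic units. By Lemma \ref{L:ops}\ref{L:ops3} and Proposition \ref{P:taut}, $v(m)=v(m(n,j))\leq c'-b$.

In the remaining cases $b>c$. Then $c<a$, so $v(j)=v(d-j)=c$. Put $q=p^c$. We have $v(m_0)=1$ if $j/q\equiv 1$ modulo $p$, and $v(m_0)=0$ otherwise. For odd $p$ this is the definition of an exceptional prime. For $p=2$ the congruence always holds and $c'=c+1$.

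\emph{Case 3: $b>c$ and $j/q\not\equiv 1$ modulo $p$.} Apply Lemma \ref{L:ops}\ref{L:ops4} with $d_1=j_1=q$. We have $m(d_1,j_1)=1$. Both $d_2=d-q$ and $j_2=j-q$ have valuation $c$, so $m(d_2,j_2)$ is prime to $p$ by Case 1. By Lucas' theorem $\binom jq\equiv j/q$ is prime to $p$ as well. Hence $v(m)=0$.

\emph{Case 4: $b>c\geq 1$ and $j/q\equiv 1$ modulo $p$.} Apply Lemma \ref{L:ops}\ref{L:ops4} with $d_1=j_1=q/p$. Now $d_2$ and $j_2$ both have valuation $c-1$, so $m(d_2,j_2)$ is again prime to $p$. The coefficient $\binom{j}{q/p}$ has valuation $1$, by the product formula used in Case 2. Hence $v(m)\leq 1$.

\emph{Case 5: $b>c=0$ and $j\equiv 1$ modulo $p$.} In this case $p$ divides $\kappa$, and we claim that $v(m)\leq v(\kappa)$. If $p$ does not divide $k-1=g-1-j$, this follows from Lemma \ref{L:ops}\ref{L:ops2}. Otherwise $p$ divides $2g-2$ but not $g-1$. Then $p=2$ and $a=1$, and the same lemma gives $v(m)\leq 1$.

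We have shown that $v(m)=v(m_0)$, except possibly in Case 5 when $p^2$ divides $\kappa$. This proves part \eqref{T:B1}. Conversely, if $p^2$ divides $\kappa$, then it divides $2g-2$, $2d$ and $2(j-1)$. So $p$ divides $d$ and $j-1$, and we are in Case 5. This proves part \eqref{T:B2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A}]
The two conditions say that $m_0(d,j)=1$. By Theorem \ref{T:B} this is equivalent to $m(d,j)=1$.
\end{proof}

\section{One-cycles and examples}

We end by deducing Theorem \ref{T:D} and listing some values of $m(d,j)$.

\subsection{One-cycles}

The relation between minimal classes and direct factors of Jacobians used below is studied over $\CC$ in \cite{BdGF, Voi}.

\begin{proof}[Proof of Theorem \ref{T:D}]
For $j=1$ we have $\kappa=\gcd(d,2g-2)$. The first factor in \eqref{E:m0} is $2$ for even $d$ and $1$ for odd $d$, and the exceptional primes are the odd prime factors of $\kappa$. So $m_0(d,1)$ is the product of the primes dividing $\kappa$, and part \eqref{T:D1} follows from Theorem \ref{T:B}.

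We turn to part \eqref{T:D2}. If $p\nmid g-1$, then every $m(0,j)$ is prime to $p$. So $\exp(\theta)$ and $\exp(-\theta)$ are classes of cycles on $J_K$ with coefficients in $\ZZ_{(p)}$. Up to sign, $c_1(\cP)$ is the pull-back of $\theta$ under addition minus its pull-backs under the two projections. Hence $\exp(c_1(\cP))$ is a product of three classes of such cycles. Conversely, suppose that $\exp(c_1(\cP))$ is the class of a cycle with coefficients in $\ZZ_{(p)}$. The class $2\theta$ is algebraic on $J_K$ by \eqref{E:Kou}, and its Fourier transform is $\pm 2w_1$ by \cite{Bea}. So $m(0,1)$ is prime to $p$, and $p\nmid g-1$ by part \eqref{T:D1}.

For part \eqref{T:D3}, let $B$ be the product of Jacobians, with its product principal polarization, and let $\iota\colon J_K\to B$ and $\pi\colon B\to J_K$ be homomorphisms with $\pi\iota=u$. The divisor classes of degree one give Abel--Jacobi maps over $K$. The sum $\gamma$ of the resulting curves in $B$ is a one-cycle of minimal class. Use the principal polarizations to identify $B$ and $J_K$ with their duals, and to identify curve classes on $J_K$ with endomorphisms of its first homology group. Then $w_1$ corresponds to the identity, and for a homomorphism $\phi\colon B\to J_K$ the class of $\phi_*\gamma$ corresponds to $\phi\hat\phi$. The one-cycle
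\[
(\pi+\hat\iota)_*\gamma-\pi_*\gamma-\hat\iota_*\gamma
\]
thus corresponds to $\pi\iota+\hat\iota\hat\pi=2u$. So $m(0,1)$ divides $2u$, and we conclude by part \eqref{T:D1}.
\end{proof}

\subsection{Examples}

For $g=4$ the number $2g-2$ is squarefree, so Theorem \ref{T:B} gives all values of $m(d,j)$. By Lemma \ref{L:ops}\ref{L:ops1} it suffices to list them for $0\leq d\leq 3$:
\[
\begin{array}{c|cccc}
 & d=0 & d=1 & d=2 & d=3\\ \hline
j=0 & 1 & 6 & 3 & 2\\
j=1 & 6 & 1 & 2 & 3\\
j=2 & 1 & 2 & 1 & 2\\
j=3 & 2 & 3 & 6 & 1
\end{array}
\]
The factors $3$ in the row $j=1$ come from an exceptional prime. The smallest genus in which \eqref{E:exc} holds with $q>1$ is $g=10$, where $m(0,3)=6$.

On the generic Jacobian $J_K$ itself, the first factor in \eqref{E:m0} is $1$ or $2$. For an odd prime $p$ dividing $g-1$, condition \eqref{E:exc} forces $k\geq pq-q+1\geq p$, and it holds for $k=p$. Thus $\theta^p/p!$ is the first divided power of $\theta$ that is not algebraic over $K$ with coefficients in $\ZZ_{(p)}$.

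\begin{remark}\label{R:corner}
The upper bound in Theorem \ref{T:B}\eqref{T:B2} is not always attained. For $(g,d,j)=(5,4,1)$ we have $\kappa=4$. The Brill--Noether curve $W^1_4\subset J^4_K$ is defined over $K$ and has class $\theta^4/12=2w_1$ by \cite[Chapter~V]{ACGH}, so $m(4,1)=2$. We do not know the exact value of $v_p(m(d,j))$ in general when $p^2$ divides $\kappa$.
\end{remark}

\end{document}
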